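# Polynomial-size (1+ε)-approximate linear programs for min- and max-knapsack

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that min-knapsack and max-knapsack on $n$ items have LP relaxations, independent of the objective, with integrality gap $1+\varepsilon$ and size $n^{O(1+\log(1/\varepsilon)/\log\log n)}$. For min-knapsack, no polynomial-size LP with any constant gap was known. For max-knapsack, it was open whether size $f(\varepsilon)n^{O(1)}$ is possible. We also give semidefinite relaxations of size $(n/\varepsilon)^{O(1)}$ for both problems, and polynomial-size $(1+\varepsilon)$-approximate LPs for any fixed number of covering constraints.

## 1. Introduction

Let $w\in\mathbb R^n_{\ge0}$. *Min-knapsack* minimizes $c\cdot x$ over $X=\{x\in\{0,1\}^n:w\cdot x\ge W\}$. *Max-knapsack* maximizes $c\cdot x$ over $X=\{x\in\{0,1\}^n:w\cdot x\le W\}$. We assume $X\neq\emptyset$.

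An *LP relaxation of size $r$* is a set $Q\supseteq X$ that is the projection of a polyhedron defined by $r$ inequalities and any number of equations. An *SDP relaxation of size $r$* uses an affine slice of the $r\times r$ positive semidefinite cone instead. The relaxation has *gap* $1+\varepsilon$ if, for every $c\ge0$, the optima over $Q$ and over $X$ are within a factor $1+\varepsilon$. The set $Q$ may not depend on $c$.

### Previous results

**Min-knapsack.** The exponentially many knapsack cover inequalities of Carr, Fleischer, Leung and Phillips [6] give gap 2. Bazzi, Fiorini, Huang and Svensson [3] obtained gap $2+\varepsilon$ with size $\varepsilon^{-O(1)}n^{O(\log n)}$. They left open whether polynomial size permits any constant gap. Pritchard [16] asked for polynomial size and gap $1+\varepsilon$, for any fixed number of covering constraints. This was known only for LPs that depend on $c$ [5, 16].

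**Max-knapsack.** Van Vyve and Wolsey [18] asked for gap $1+\varepsilon$ with size polynomial in $n$ and/or $1/\varepsilon$. Bienstock [4] achieved size $n^{O(1/\varepsilon)}$. Whether size $f(\varepsilon)n^{O(1)}$ is possible is called "a notorious open problem" in [3].

To my knowledge these are the best previous bounds. The recent packing formulations of Eisenbrand, Fiorini, Rohwedder and Wei [7] also have $1/\varepsilon$ in the exponent. Exact formulations can require size $2^{\Omega(\sqrt n)}$ [15], and auxiliary variables are necessary even for approximation schemes [8].

### New results

Throughout, $n\ge16$, $0<\varepsilon<1$, and logarithms are binary.

**Theorem 1.** Every min-knapsack set and every max-knapsack set has an LP relaxation with gap $1+\varepsilon$ and size
$$\Big(\frac{\log n}{\varepsilon}\Big)^{O(\log n/\log\log n)}=n^{O\left(1+\frac{\log(1/\varepsilon)}{\log\log n}\right)}.$$

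The size is polynomial even for $\varepsilon=1/\mathrm{polylog}\,n$. Treating the cases $1/\varepsilon\le\log n$ and $1/\varepsilon>\log n$ separately shows that it is always at most $n^{O(1)}+2^{O(1/\varepsilon)}$. This settles both problems stated in [3]. In contrast, the matching polytope requires size $n^{\Omega(1/\varepsilon)}$ [17].

**Theorem 2.** Both problems have SDP relaxations with gap $1+\varepsilon$ and size $(n/\varepsilon)^{O(1)}$.

**Theorem 3.** For fixed $d$ and $\varepsilon$, minimization over $\{x\in\{0,1\}^n:w^r\cdot x\ge W_r,\ r=1,\dots,d\}$, where all $w^r\ge0$, has a polynomial-size LP relaxation with gap $1+\varepsilon$.

Theorem 3 answers Pritchard's question for 0/1 variables.

Like the main theorem of [3], these are existence results: I do not claim that the formulations can be written down in polynomial time. Whether *linear* size $(n/\varepsilon)^{O(1)}$ is possible for all $\varepsilon$ remains open.

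### Approach

One step of our construction resembles the recipe of Anderson, Huchette, Ma, Tjandraatmadja and Vielma [2] for formulating neural networks. They attach indicator variables to the pieces of a disjunction, relax each piece to a simple superset, and bound the objective by Lagrangian duality. Over a box, the bound splits by coordinates.

We work with a disjunction indexed by the first position at which a string determined by $c$ differs from a string determined by $x$. The exact indicators of this disjunction have exponential rank. The main new step replaces them by approximate indicators whose *error bounds themselves* have small nonnegative rank. These let a single LP simulate a dynamic program for all objectives at once. We also use Karchmer–Wigderson games to build formulations, following Hrubeš [11] and [3].

## 2. Preliminaries

A *matrix* is a real function on a product $\mathcal A\times\mathcal B$ of rows and columns. Products of matrices are entrywise, scalars denote constant matrices, and $[\cdot]$ denotes an indicator. A *rectangle* is a product subset of $\mathcal A\times\mathcal B$.

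Let $\operatorname{rk}M$ be the least $r$ such that $M(a,b)=\langle f(a),g(b)\rangle$, where $f$ and $g$ take values in $\mathbb R^r_{\ge0}$ (the LP case) or in the $r\times r$ positive semidefinite cone (the SDP case). Direct sums and tensor products show that $\operatorname{rk}$ is subadditive and submultiplicative. The SDP rank is at most the LP rank.

Given a size parameter $R$, write
$$M\preceq N\quad\text{if}\quad \operatorname{rk}(N-M)\le R^{O(1)}.$$
We may add $R^{O(1)}$ such inequalities with nonnegative coefficients, and we may multiply one by a matrix $\succeq0$. These operations are nested only to bounded depth. Thus all exponents are absolute constants, except in Section 8, where they depend on $d$ and $\varepsilon$.

A nonnegative matrix with $R^{O(1)}$ distinct columns is $\succeq0$. An inequality holds *on a rectangle* if it holds after multiplication by the indicator of that rectangle. In the applications, $R\ge n$.

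**Lemma 1** (Yannakakis [19]; see [10] for the SDP case). Let $S(c,x)$ be affine in $x$, and suppose that $S\succeq0$ as a matrix with columns $x\in X$. Then some relaxation $Q\subseteq[0,1]^n$ of size $R^{O(1)}$ satisfies $S(c,x)\ge0$ for all rows $c$ and all $x\in Q$.

*Proof.* Write $S=\langle f(c),g(x)\rangle$. Let $Q$ consist of those $x\in[0,1]^n$ for which some $y$ in the cone satisfies $S(c,x)=\langle f(c),y\rangle$ for all $c$. These conditions are linear equations in $(x,y)$. ∎

The next lemma is a standard Lagrangian bound, similar to that of [2], in the form we need.

**Lemma 2.** Let $\Pi=\{\xi\in[0,1]^n:B\xi\ge b\}$ be nonempty and have $R^{O(1)}$ constraints. Put $\pi(c)=\min_{\xi\in\Pi}c\cdot\xi$. Then $c\cdot x\succeq\pi(c)$ on the columns $x\in\Pi$.

*Proof.* Take optimal multipliers $\lambda=\lambda(c)\ge0$ and put $e=c-B^{\mathsf T}\lambda$. By LP duality,
$$c\cdot x-\pi(c)=\lambda\cdot(Bx-b)+\sum_i\big(e_i^+x_i+e_i^-(1-x_i)\big).$$
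The right side is a sum of $R^{O(1)}$ nonnegative rank-one matrices. ∎

We use three standard facts.

**Fact A** (noisy binary search [9], with Newman's reduction of randomness [14]). Two players holding distinct $N$-bit strings can find the first position where they differ with error probability at most $\beta<1/2$. This takes $O(\log(N/\beta))$ bits of shared randomness and communication in total.

**Fact B** [13]. Every linear threshold function on $N$ bits can be represented with integer weights and threshold of $O(N\log N)$ bits. For a monotone function the weights can be taken positive.

**Fact C.** Suppose a linear threshold function is 0 on $U\subseteq\{0,1\}^N$ and 1 on $V\subseteq\{0,1\}^N$. Then $U\times V$ can be partitioned into $N^{O(1)}$ rectangles, each with a fixed coordinate in which all its pairs differ.

Fact C follows from the Karchmer–Wigderson theorem [12]. Indeed, by Fact B and iterated addition, threshold functions have (non-monotone) formulas of depth $O(\log N)$.

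## 3. Selectors

Suppose each row determines a string $u\in\{0,1\}^L$ and each column determines a string $v\in\{0,1\}^L$, with $u_L=1$ and $v_L=0$. We assume $L\ge16$ and pad shorter strings with leading zeros. Put $D_i=[u_i\ne v_i]$.

For $0<\eta<1/2$, an *$\eta$-selector* is a family of matrices $Z_1,\dots,Z_L$ such that:

- **(S1)** $Z_j\succeq0$ and $Z_j=Z_jD_j$ for every $j$;
- **(S2)** $\sum_jZ_j=1$;
- **(S3)** $D_i\sum_{j>i}Z_j\preceq\eta D_i$ for every $i$.

Thus a selector picks a differing position and rarely overlooks an earlier one. Condition (S3) is much stronger than the corresponding entrywise inequality.

**Proposition 3.** In the LP case, $\eta$-selectors exist with $R=(\log L/\eta)^{\log L/\log\log L}$. Note that $R\ge L/\eta$.

*Proof.* Consider any protocol between a row player and a column player that uses $O(\log R)$ bits of shared randomness and communication. Call the seed together with the transcript its *record*. The inputs that produce a given record form a rectangle. Hence the expectation of any nonnegative function of the record is $\succeq0$. This gives two rules.

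1. If the record determines events $\mathcal E$ and $\mathcal E_a$ with $\mathcal E\subseteq\bigcup_a\mathcal E_a$, then $\Pr\mathcal E\preceq\sum_a\Pr\mathcal E_a$.
2. Suppose that the conditional probability of an event $\mathcal E$, given the inputs and the record, depends only on the record and is at most $\beta$. Then $\Pr\mathcal E\preceq\beta$.

*The hash.* Put $k=\lceil\sqrt{\log L}\,\rceil$ and $m=\lceil\log L/\log k\rceil$. Let $q$ be the least power of two with $q\ge2mk/\eta$. Then $q^{m+k}\le R^{O(1)}$.

Pad the strings to length $k^m$, and place their positions from left to right at the leaves of a complete $k$-ary tree. Draw independent uniform $\omega_1,\dots,\omega_m\in\mathbb F_q$. The hash of a leaf is its bit. The hash of a node of height $h$ whose children have hashes $y_1,\dots,y_k$ is $\sum_a y_a\omega_h^{a-1}$. A node *differs* if its hashes for $u$ and $v$ differ.

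*The protocol.* Start at the root. At the current node, apply Fact A to the two lists of child hashes, with fresh randomness and error $\eta/(2m)$. Move to the child containing the returned position, which is arbitrary if the lists agree. On reaching a leaf, exchange its bits. Output that position if the bits differ, and output the last position otherwise.

This uses $O(m\log q)$ bits. Let $Z_j$ be the probability of output $j$. Then (S1) and (S2) hold.

*Proof of (S3).* Fix $i$ and work on the two rectangles where $D_i=1$. Let $a_h$ be the ancestor of $i$ at height $h$. For $1\le h\le m$ define two events.

- $\mathcal C_h$: the node $a_{h-1}$ differs but $a_h$ does not.
- $\mathcal W_h$: the visited node $\nu$ of height $h$ differs, and one of the following occurs. Either the chosen child does not differ; or $\nu=a_h$, the node $a_{h-1}$ differs, and the chosen child is to the right of $a_{h-1}$.

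Suppose none of these events occurs. Then all $a_h$ differ, all visited nodes differ, and the descent never passes to the right of the path to $i$. So the output is at most $i$.

The record determines all these events if the players also exchange the hashes of the $a_h$ and of the visited nodes. This costs $O(m\log q)$ further bits. By rule 1,
$$\sum_{j>i}Z_j\preceq\sum_h(\Pr\mathcal C_h+\Pr\mathcal W_h).$$

We bound each summand using a separate protocol.

For $\mathcal C_h$, draw only $\omega_1,\dots,\omega_{h-1}$ and exchange the child hashes of $a_h$. Given this record, the event depends only on $\omega_h$. It requires $\omega_h$ to be a root of a known nonzero polynomial of degree less than $k$. Rule 2 gives $\Pr\mathcal C_h\preceq k/q\le\eta/(2m)$.

For $\mathcal W_h$, draw all of $\omega$, run the descent down to height $h$, and exchange the child hashes of the current node. Given this record, the event depends only on the fresh randomness for this step. It implies an error in the protocol of Fact A. Rule 2 gives $\Pr\mathcal W_h\preceq\eta/(2m)$.

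Each of these protocols uses $O((m+k)\log q)$ bits. Summing proves (S3). ∎

For any strings and any power of two $q$, the events $\mathcal C_h$ alone give
$$D_i\Pr[\text{the root does not differ}]\preceq (mk/q)D_i,\tag{1}$$
with rank $q^{O(m+k)}$. We will use this in Section 7.

Sections 4–6 use only the existence of selectors for some $R\ge L/\eta$. They apply to both the LP and SDP cases.

## 4. Contradictory outcomes are rare

Apply $\ell=O(1)$ selectors in sequence. The strings $u^a,v^a$ used in step $a$ may depend on the earlier outcomes $j_1,\dots,j_{a-1}$. For $J=(j_1,\dots,j_\ell)$, let $Z_J$ be the product of the corresponding selector matrices. Then $\sum_JZ_J=1$.

The *skipped bits* of $J$ are the bits $u^a_i$ (for a row) or $v^a_i$ (for a column) with $i<j_a$. A rectangle *conflicts with $J$* if some linear threshold function of the skipped bits takes one value on all its rows and the other value on all its columns.

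**Lemma 4.** For each $J$, partition the domain into $R^{O(1)}$ rectangles. Let $K_J$ be the indicator of a union of some of them, each of which conflicts with $J$. Then
$$\sum_JZ_JK_J\preceq2\ell\eta.$$

*Proof.* Fact C refines the partition so that
$$K_J=\sum_a\sum_{i<j_a}K_{J,a,i},$$
where $K_{J,a,i}$ is the indicator of $R^{O(1)}$ disjoint rectangles on which $u^a_i\ne v^a_i$.

Fix $a$. The witness $i$ depends on $j_a$, so (S3) does not apply directly. We therefore use a second copy $Z'$ of the selector applied in step $a$ after the history $j_1,\dots,j_{a-1}$. Multiply each term of $\sum_{J,i}Z_JK_{J,a,i}$ by $1=\sum_{j'}Z'_{j'}$.

By (S3), the terms with $j'>i$ sum to
$$\sum_{J,i}Z_JK_{J,a,i}\sum_{j'>i}Z'_{j'}\ \preceq\ \eta\sum_{J,i}Z_JK_{J,a,i}\ \preceq\ \eta.$$

The terms with $j'\le i$ have sum $\preceq\sum_JZ_J\sum_{j'<j_a}Z'_{j'}$. Sum out the steps after $a$ using (S2). For each history, what remains is its weight times
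$$\sum_{j'}Z'_{j'}\sum_{j>j'}Z'_j\ \preceq\ \eta\sum_{j'}Z'_{j'}=\eta,$$
by (S1) and (S3). The weights of the histories sum to 1. So each $a$ contributes at most $2\eta$. ∎

### Comparisons

Let $t$ depend on the row and $s$ on the column, both integers in $[0,2^{L-1})$. Apply a selector to the binary expansions $u$ of $2t+1$ and $v$ of $2s$, most significant bit first. Outcome $j$ answers *yes* if $(u_j,v_j)=(0,1)$ and *no* if $(u_j,v_j)=(1,0)$. Define
$$G(t,s)=\sum_jZ_j[\text{yes}],\qquad\text{so that}\qquad 1-G(t,s)=\sum_jZ_j[\text{no}].$$
Then $0\preceq G\preceq1$, and $G$ approximates $[s>t]$. Put $\delta=6\eta$ and $G_a=G(t_a,s_a)$.

**Lemma 5.** Each product below is $\preceq\delta$ on any rectangle where its hypothesis holds.

- **(a)** $(1-G_1)G_2$, if $t_1\le t_2$ and $s_2\le s_1$.
- **(b)** $G_1G_2(1-G_3)$, if $s_3=s_1+s_2$ and $t_3\le t_1+t_2+1$.
- **(c)** $(1-G_1)(1-G_2)G_3$, if $s_3=s_1+s_2$ and $t_3\ge t_1+t_2$.
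- **(d)** $G$, if $s\le\sigma\le t$ for a fixed integer $\sigma$.
- **(e)** $1-G$, if $t<\sigma\le s$ for a fixed integer $\sigma$.

*Proof.* For outcome $j$, let $\alpha$ be the $L$-bit number $u_1\cdots u_{j-1}10\cdots0$. Define $\beta$ from $v$ in the same way. These are the values of one affine function on the skipped bits of the row and of the column. Moreover,
$$\text{yes}\Rightarrow \alpha\ge2t+2,\ \beta\le2s;\qquad\text{no}\Rightarrow\alpha\le2t+1,\ \beta\ge2s+1.\tag{2}$$
For fixed outcomes, the prescribed answers define a rectangle. On it, (2) gives the following.

| Case | Every row satisfies | Every column satisfies |
|---|---|---|
| (a) | $\alpha_1<\alpha_2$ | $\beta_1>\beta_2$ |
| (b) | $\alpha_1+\alpha_2>\alpha_3$ | $\beta_1+\beta_2<\beta_3$ |
| (c) | $\alpha_1+\alpha_2\le\alpha_3$ | $\beta_1+\beta_2>\beta_3$ |
| (d) | $\alpha>2\sigma$ | $\beta\le2\sigma$ |
| (e) | $\alpha<2\sigma$ | $\beta>2\sigma$ |

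Each is a conflict, so Lemma 4 applies with $\ell\le3$. ∎

## 5. Thresholds and gates

By Fact B, we may assume that the weights are positive integers and that $W$ is a nonnegative integer with $W+\sum_iw_i<2^{L-1}$, where $n<L=O(n\log n)$. For max-knapsack, fix $x_i=0$ whenever $w_i>W$ and discard those items.

Columns are now the points $x\in X$. Rows are the vectors $c\ge0$ whose optimum over $X$ is 1. Objectives with optimum 0 are trivial. By scaling and Lemma 1, it suffices to prove
$$1\preceq(1+\varepsilon)\,c\cdot x\quad\text{(min)},\qquad c\cdot x\preceq1+\varepsilon\quad\text{(max)}.\tag{3}$$

Place the items at distinct leaves of a complete binary tree of height $H=\lceil\log n\rceil$. Let $I_\nu$ be the set of items below node $\nu$, and put $s_\nu=\sum_{i\in I_\nu}w_ix_i$.

Put $\gamma=\varepsilon/(100H)$. Choose a grid $0=\Delta_0<\Delta_1<\dots<\Delta_C$ with $C=O(\gamma^{-1}\log(n/\gamma))$ and
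$$\Delta_1\le\gamma/n,\qquad\Delta_{p+1}=(1+\gamma)\Delta_p\ \ (1\le p<C),\qquad\Delta_{C-1}=1.$$
In particular, $\Delta_{p+1}\le(1+\gamma)\Delta_p+\Delta_1$ for $0\le p<C$. Set
$$\eta=\frac{\gamma}{864(C+1)^3},\qquad\text{so that}\qquad 1/\eta=(\log n/\varepsilon)^{O(1)}.\tag{4}$$

For $1\le p\le C$ define the thresholds
$$t_{\nu,p}=\begin{cases}\max\{w(S):S\subseteq I_\nu,\ c(S)<\Delta_p\}&\text{(min)},\\ \min\big(\{W\}\cup\{w(S)-1:S\subseteq I_\nu,\ c(S)\ge\Delta_p\}\big)&\text{(max)}.\end{cases}$$
They are nondecreasing in $p$. Put $G_{\nu,p}=G(t_{\nu,p},s_\nu)$.

At a leaf, $s_\nu$ takes at most two values. So the exact first-difference indicators form a selector, and we use that one. Then $G_{\nu,p}=[c_ix_i\ge\Delta_p]$ at the leaf of item $i$, and $G_{\nu,p}=0$ at an empty leaf.

We cannot afford an additive error of $\delta$ at every node. Instead, we charge errors to the budgets
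$$b_\nu=\begin{cases}4\sum_{i\in I_\nu}c_ix_i&\text{(min)},\\ 2\lambda s_\nu+\sum_{i\in I_\nu}(c_i-\lambda w_i)^+&\text{(max)}.\end{cases}$$
Here $\lambda=\lambda(c)\ge0$ is an optimal multiplier for the fractional max-knapsack problem. That problem has an optimal solution with at most one fractional item, and each single item is feasible. Therefore its value satisfies $\lambda W+\sum_i(c_i-\lambda w_i)^+\le2$.

The budgets are $\succeq0$, and each internal budget is the sum of its children's budgets. Also $b_{\rm root}=4c\cdot x$ (min) and $b_{\rm root}\preceq4$ (max).

**Lemma 6.** For all $\nu$ and $1\le p\le C$ there is a *gate* $\Gamma_{\nu,p}$ with
$$0\preceq\Gamma_{\nu,p}\preceq1,\qquad\Delta_p\Gamma_{\nu,p}\preceq b_\nu,\qquad G_{\nu,p}(1-\Gamma_{\nu,p})\preceq\delta.$$
At leaves $\Gamma_{\nu,p}=G_{\nu,p}$, and for max-knapsack $\Gamma_{\nu,C}=0$.

*Proof.* At a leaf the claims hold entrywise, and the matrices have at most two distinct columns. Now fix an internal node and drop the subscripts $\nu,p$.

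*Max-knapsack.* Round $s$ up to the next number of the form $2^a-1$, and let $\bar s$ be the minimum of that number and $W$. Then $s\le\bar s\le2s$, and $\bar s$ takes $O(L)$ values. Put $\Gamma=[t<\bar s]$, so that $0\preceq\Gamma\preceq1$.

If $\Gamma=1$, some $S\subseteq I_\nu$ has $w(S)\le\bar s$ and $c(S)\ge\Delta$. Since there are only $O(L)$ distinct columns,
$$\Delta\Gamma\preceq\lambda\bar s+\sum_{i\in I_\nu}(c_i-\lambda w_i)^+.$$
Adding $\lambda(2s-\bar s)\succeq0$ gives $\Delta\Gamma\preceq b$.

Lemma 5(d), summed over the rectangles $\{t\ge\sigma,\ \bar s=\sigma\}$, gives $G(1-\Gamma)\preceq\delta$. Finally, $\Delta_C>1$ implies $t_{\nu,C}=W$, so $\Gamma_{\nu,C}=0$.

*Min-knapsack.* Order $I_\nu$ by nonincreasing weight. Append a dummy item with weight, cost and $x$-value zero. Let $A=\{i:c_i<\Delta/2\}$, which contains the dummy. Apply a selector $Z$ to the indicator string of $A$ and the string $x$ on these items.

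For outcome $j$, label each column by a pair $(\kappa,U)$. Here $\kappa=\sum_{i<j}x_i$, and $U$ is $\sum_{i>j}w_ix_i$ rounded down to a multiple of $w_j/2$. For the dummy, $U=0$. There are $O(n^2)$ labels. Relax the set of columns with a given label to
$$\Pi=\Big\{\xi:\ 0\le\xi\le1,\ \sum_{i<j}\xi_i=\kappa,\ \sum_{i>j}w_i\xi_i\ge U\Big\},$$
and let $\pi(c)$ be the minimum cost over $\Pi$. Define
$$O_j=[j\notin A,\ x_j=1]+[j\in A,\ x_j=0,\ \pi(c)\ge\Delta/4],\qquad\Gamma=\sum_jZ_jO_j.$$
Then $0\preceq\Gamma\preceq1$. We also have $\Delta O_j\preceq b$. This follows from $c_j\ge\Delta/2$ on the first event, from Lemma 2 on the second, and from $b\succeq0$ elsewhere. Hence $\Delta\Gamma\preceq b$.

To bound $G(1-\Gamma)$, apply Lemma 4 to $Z$ and the selector defining $G$. Fix both outcomes and a label. We must consider the rectangle where $j\in A$, $x_j=0$, $\pi(c)<\Delta/4$, and the comparison answers yes.

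Write $A_{<j}=\{i\in A:i<j\}$. Split the rows according to whether $|A_{<j}|$ is less than, greater than, or equal to $\kappa$. The first two parts are conflicts, by counting the skipped bits of $Z$.

In the third part, $A_{<j}$ consists of the $\kappa$ cheapest items before $j$. Take an optimal $\xi\in\Pi$ with at most one fractional coordinate after $j$. Round the coordinates after $j$ to the nearest integer, obtaining a set $S$. This at most doubles their cost and loses weight at most $w_j/2$. So $A_{<j}\cup\{j\}\cup S$ has cost at most $2\pi(c)+c_j<\Delta$. The definitions of $t$ and $U$ give
$$t\ge w(A_{<j})+U+w_j/2,\qquad s\le\sum_{i<j}w_ix_i+U+w_j/2.$$
By (2),
$$\alpha-2w(A_{<j})\ >\ 2U+w_j\ \ge\ \beta-2\sum_{i<j}w_ix_i.$$
This is again a conflict. Thus $G(1-\Gamma)\preceq4\eta\le\delta$. ∎

## 6. Proof of Theorem 1

Put $F_{\nu,p}=G_{\nu,p}\Gamma_{\nu,p}$ for $1\le p\le C$. Lemma 6 gives
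$$0\preceq F\preceq G\preceq1,\qquad1-F\preceq1-G+\delta.\tag{5}$$
Set $F_{\nu,0}=1$ and $F_{\nu,C+1}=0$. Define approximate indicators and a potential by
$$z_{\nu,p}=F_{\nu,p}-F_{\nu,p+1},\qquad\phi_\nu=\sum_{p=0}^C\Delta_pz_{\nu,p}=\sum_{p=1}^C(\Delta_p-\Delta_{p-1})F_{\nu,p}.$$
Then $\sum_pz_{\nu,p}=1$. Also $z_{\nu,p}=z^+_{\nu,p}-z^-_{\nu,p}$, where
$$z^+_{\nu,p}=F_{\nu,p}(1-F_{\nu,p+1})\succeq0,\qquad z^-_{\nu,p}=(1-F_{\nu,p})F_{\nu,p+1}\succeq0.$$

**Lemma 7.** If $\nu$ has children $\nu'$ and $\nu''$, then
$$\phi_\nu\preceq(1+\gamma)(\phi_{\nu'}+\phi_{\nu''})+2\Delta_1+\gamma b_\nu\qquad\text{(min)},$$
$$\phi_{\nu'}+\phi_{\nu''}\preceq(1+\gamma)\phi_\nu+2\Delta_1+\gamma b_\nu\qquad\text{(max)}.$$

*Proof.* Apart from $\gamma b_\nu$, the right side minus the left side equals
$$\sum_{p,p',p''}g(p,p',p'')\,z_{\nu,p}\,z_{\nu',p'}\,z_{\nu'',p''},$$
where
$$g=\begin{cases}(1+\gamma)(\Delta_{p'}+\Delta_{p''})+2\Delta_1-\Delta_p&\text{(min)},\\(1+\gamma)\Delta_p+2\Delta_1-\Delta_{p'}-\Delta_{p''}&\text{(max)}.\end{cases}$$
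Substitute $z=z^+-z^-$. This gives at most $8(C+1)^3$ terms $\pm g\,M$, where $M$ is a product of six factors of the form $F$ or $1-F$. Terms with a nonnegative coefficient are $\succeq0$. By (4), it suffices to show that each remaining nonzero term satisfies
$$|g|M\preceq18\delta\,b_\nu.\tag{6}$$

Let $p^*=\max(p,p',p'')$. We have $p^*\ge1$, because $z^-_{\mu,0}=0$ for every node $\mu$ and $g(0,0,0)>0$. Hence $|g|\le6\Delta_{p^*}$. The product $M$ has a factor $F_{\mu,r}=G_{\mu,r}\Gamma_{\mu,r}$ with $\mu\in\{\nu,\nu',\nu''\}$ and $p^*\le r\le C$. Write $M=\Gamma_{\mu,r}M'$.

We claim that $M'$, with each $F$ read as $G$, contains a product from Lemma 5.

- Suppose a factor $z^-$ occurs. It is nonzero, so its index lies between 1 and $C-1$, and (a) applies. If no such factor occurs, then $g<0$ and one of the next two cases holds.
- For min-knapsack, $g<0$ implies $p\ge1$, $p',p''<C$, and $\Delta_{p'+1}+\Delta_{p''+1}\le\Delta_p$. Taking the union of optimal subsets gives $t_{\nu,p}\ge t_{\nu',p'+1}+t_{\nu'',p''+1}$. So (c) applies.
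- For max-knapsack, $p<C$ because $F_{\nu,C}=0$. Then $g<0$ implies $\Delta_{p+1}\le\Delta_{p'}+\Delta_{p''}$. If $p',p''\ge1$, then $t_{\nu,p+1}\le t_{\nu',p'}+t_{\nu'',p''}+1$. This is trivial when a threshold on the right equals $W$, and follows by taking a union otherwise. So (b) applies. If instead, say, $p''=0$, then $p'\ge1$, $t_{\nu,p+1}\le t_{\nu',p'}$ and $s_{\nu'}\le s_\nu$. So (a) applies.

Bound the other factors of $M'$ by 1. Use (5) to replace each $F$ by $G$, and at most two factors $1-F$ by $1-G$ at an additive cost of $\delta$ each. Lemma 5 then gives $M'\preceq3\delta$. Therefore
$$|g|M\preceq18\delta\,\Delta_r\Gamma_{\mu,r}\preceq18\delta\,b_\mu\preceq18\delta\,b_\nu,$$
which is (6). ∎

We now sum Lemma 7 over the tree. There are fewer than $2n$ internal nodes, so the terms $2\Delta_1$ total at most $4\gamma$. The budgets on each level sum to $b_{\rm root}$. At the leaf of item $i$, the potential is the largest grid value not exceeding $c_ix_i$, and it has at most two distinct columns.

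**Min-knapsack.** Multiply the inequalities at depth $h$ by $(1+\gamma)^h$ and add them. Since the leaf potentials have sum $\preceq c\cdot x$,
$$\phi_{\rm root}\preceq(1+\gamma)^H\big((1+4\gamma H)\,c\cdot x+4\gamma\big).$$
Every set of cost less than 1 is infeasible. Thus $t_{{\rm root},p}<W\le s_{\rm root}$ for $1\le p\le C-1$. Lemma 5(e) and (5) give $F_{{\rm root},p}\succeq1-2\delta$ for these $p$, and hence $\phi_{\rm root}\succeq1-2\delta$. Since $\delta\le\gamma\le\gamma H=\varepsilon/100$,
$$1-0.07\varepsilon\preceq(1+0.07\varepsilon)\,c\cdot x.$$
This implies (3).

**Max-knapsack.** Since $F_{{\rm root},C}=0$, we have $\phi_{\rm root}\preceq1$. Since $c_i\le1$, the leaf of item $i$ satisfies $c_ix_i\preceq(1+\gamma)\phi_\nu+\Delta_1$. Multiply the inequalities at depth $h$ by $(1+\gamma)^{H-1-h}$ and add them. We obtain
$$c\cdot x\preceq(1+\gamma)^{H+1}(1+4\gamma+4\gamma H)+\gamma\le1+\varepsilon.$$

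In both cases we have a relaxation of size $R^{O(1)}$. Proposition 3, equation (4) and $L=O(n\log n)$ give the size in Theorem 1. ∎

## 7. Proof of Theorem 2

By Sections 4–6, it suffices to construct SDP selectors with $R=L/\eta$. We amplify (1) by expander walks [1] and check that the spectral analysis is valid for $\preceq$.

If $M=\langle f,g\rangle$ has ordinary rank $r$, then $M^2=\langle ff^{\mathsf T},gg^{\mathsf T}\rangle$ has SDP rank at most $r$. Consequently:

> (∗) A positive semidefinite quadratic form in $R^{O(1)}$ matrices, each of ordinary rank $R^{O(1)}$, is $\succeq0$.

**An equality test.** For now let $u,v\in\{0,1\}^L$ be arbitrary. Use the hash of Section 3, now with $q$ the least power of two that is at least $(16mk)^2$. Then $q^{m+k}=L^{O(1)}$.

For a seed $\omega\in\mathbb F_q^m$, let $P_\omega$ be the indicator that the root hashes agree. Both $P_\omega$ and $1-P_\omega$ have LP rank at most $q$. Write $\mathbb E$ for the average over seeds. By (1),
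$$D_i\,\mathbb EP_\omega\preceq q^{-1/2}D_i.$$

Let $\Lambda$ be a symmetric stochastic operator on the seeds, with $q^{O(1)}$ nonzero entries per row and norm at most $q^{-1/4}$ on vectors of mean zero. A suitable power of a constant-degree expander has these properties. Define matrices
$$V^0_\omega=1,\qquad V^{h+1}_\omega=P_\omega\,(\Lambda V^h)_\omega.$$
Put $\zeta=\eta/(2L)$, and let $T$ be the least integer with $q^{-T/4}\le\zeta^2$. For $h\le T$, the LP rank of $V^h_\omega$ is at most $q^{O(T)}=R^{O(1)}$.

Write $\|V\|^2=\mathbb EV_\omega^2$. For fixed $h<T$, put $\mu=\mathbb EV^h_\omega$ and $Y=\Lambda V^h-\mu$. Then
$$(V^{h+1}_\omega)^2=2P_\omega\mu^2+2P_\omega Y_\omega^2-P_\omega(\mu-Y_\omega)^2\preceq2P_\omega\mu^2+2Y_\omega^2.$$
By (∗), $\mu^2\preceq\|V^h\|^2$ and $\|Y\|^2\preceq q^{-1/2}\|V^h\|^2$. Averaging over seeds and using $q\ge256$ gives
$$D_i\|V^{h+1}\|^2\preceq4q^{-1/2}D_i\|V^h\|^2\preceq q^{-1/4}D_i\|V^h\|^2.$$
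A nonnegative linear combination of these $T$ inequalities gives $D_i\|V^T\|^2\preceq\zeta^2D_i$.

Put $E=\mathbb EV^T_\omega\succeq0$. By (∗), $E\preceq\zeta/2+\|V^T\|^2/(2\zeta)$. Hence
$$D_iE\preceq\zeta D_i.\tag{7}$$
The hash is linear, so $E$ depends only on $u-v$. Also $E=1$ when $u=v$.

**The selector.** Now assume $u_L=1$ and $v_L=0$. Let $E_j$ be $E$ evaluated after zeroing all positions $\ge j$ in both strings. Then $E_1=1$, and $E_j=E_{j+1}$ wherever $D_j=0$. Therefore $D_jE_j=E_j-E_{j+1}+D_jE_{j+1}$. For $i<L$ this telescopes to
$$\sum_{j\le i}D_jE_j=1-E_{i+1}+\sum_{j\le i}D_jE_{j+1}.\tag{8}$$
By (7), $0\preceq D_jE_{j+1}\preceq\zeta D_j$. Define
$$Z_j=\frac{D_jE_j}{1+L\zeta}\quad(j<L),\qquad Z_L=1-\sum_{j<L}Z_j.$$
Equation (8) with $i=L-1$ gives $Z_L\succeq0$. So (S1) and (S2) hold. For $i<L$, equation (8) also gives $\sum_{j>i}Z_j\preceq L\zeta+E_{i+1}$. Multiplying by $D_i$ proves (S3), since $(L+1)\zeta\le\eta$. ∎

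## 8. Proof of Theorem 3

Again the rows are the objectives with optimum 1, and the columns are the feasible $x$, which we also view as sets. Put
$$\gamma=\frac{\varepsilon}{4d(d+1)},\qquad T=d+\lceil1/\gamma\rceil,\qquad\eta=\frac{\varepsilon}{8dT},\qquad A=\{i:c_i<\gamma\}.$$
Use Proposition 3 with $L=n+1$. For fixed $d$ and $\varepsilon$, the parameter $R$ is polynomial in $n$.

**The disjunction.** For each constraint $r$, order the items by nonincreasing $w^r_i$ and append a dummy as in Lemma 6. Apply $T$ successive selectors to the indicator strings of $A$ and $x$, each restricted to the positions after the preceding outcome. Once the dummy is reached, the remaining selectors act on the dummy alone.

Fix the sequence $J$ of all $dT$ outcomes. Let $F$ be the set of real items that were output. Let $P$ be the set of real items that, for some $r$, lie at or before the last outcome in order $r$. Every item of $P\setminus F$ occurs as a skipped position. Moreover, $Z_J$ vanishes unless $A$ and $x$ differ on every item of $F$.

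Let $M_r=\max_{i\notin P}w^r_i$, with $M_r=0$ if $P$ contains all items. Label each column by:

- the set $x\cap F$;
- the count $\kappa=|x\cap(P\setminus F)|$;
- for each $r$, the number $U_r$ obtained by rounding $w^r(x\setminus P)$ down to a multiple of $M_r$, with $U_r=0$ if $M_r=0$.

There are polynomially many labels. For a given label, let $\pi(c)$ be the minimum cost over
$$\Pi=\Big\{\xi\in[0,1]^n:\ \xi_F=x_F,\ \sum_{i\in P\setminus F}\xi_i=\kappa,\ \sum_{i\notin P}w^r_i\xi_i\ge U_r\ \text{ for all }r\Big\}.$$
Let $K_J$ indicate that $A$ and $x$ differ throughout $F$ and that $\pi(c)<1-\varepsilon/4$. By Lemma 2,
$$c\cdot x\succeq(1-\varepsilon/4)\Big(1-\sum_JZ_JK_J\Big).\tag{9}$$

**The conflicts.** Fix $J$ and a label, and consider the rectangle where $K_J=1$. The rows with $|A\cap(P\setminus F)|<\kappa$ give a conflict, as do those with $|A\cap(P\setminus F)|>\kappa$. Assume equality. Then $A\cap(P\setminus F)$ consists of the $\kappa$ cheapest items of $P\setminus F$.

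Each item of $x\cap F$ costs at least $\gamma$, and $\pi(c)<1$. So $|x\cap F|<1/\gamma$. If some item lies outside $P$, then each order $r$ produced $T$ real outcomes. At least $d+1$ of these lie in $A\setminus x$, and each has $w^r$-weight at least $M_r$. Hence there is a set $F'\subseteq F\setminus x$ with
$$c(F')\le\varepsilon/4,\qquad w^r(F')\ge(d+1)M_r\quad\text{for all }r.$$
If $P$ contains all items, $F'=\emptyset$ has these properties.

Take an optimal $\xi\in\Pi$ with at most $d$ fractional coordinates outside $P$. The set
$$Y=\big(A\cap(P\setminus F)\big)\cup(x\cap F)\cup F'\cup\{i\notin P:\xi_i=1\}$$
can be chosen to depend only on the row, $J$ and the label. Its cost is at most $\pi(c)+\varepsilon/4<1$, so it violates some constraint. Split the rows according to the first violated constraint $r$.

The number $B=w^r(x\cap F)+U_r+M_r$ is fixed by the label, and
$$w^r\big(A\cap(P\setminus F)\big)+B\ \le\ w^r(Y)\ <\ W_r\ \le\ w^r(x)\ \le\ w^r\big(x\cap(P\setminus F)\big)+B.$$
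This is a conflict.

Lemma 4 now gives $\sum_JZ_JK_J\preceq2dT\eta=\varepsilon/4$. By (9),
$$c\cdot x\succeq(1-\varepsilon/4)^2\ge\frac1{1+\varepsilon}.$$
Lemma 1 completes the proof. ∎
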